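\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\bd}{\mathbf d}
\newcommand{\ba}{\mathbf a}
\newcommand{\kk}{\mathsf k}
\newcommand{\mm}{\mathsf m}
\newcommand{\KK}{\mathsf K}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Ree}{\operatorname{Re}}

\title[Energy dissipation from smooth data]{Logarithmic Lower Bounds on Energy Dissipation\\
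for the Unforced Navier--Stokes Equations with Smooth Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct solutions of the unforced Navier--Stokes equations on $\T^3$
whose initial data converge in $C^\infty$ as the viscosity $\nu$ tends to
zero, and which dissipate an energy of at least $|\log\nu|^{-\omega(\nu)}$
in bounded time. Here $\omega$ is any prescribed function tending to
infinity. The velocity increments obey the same lower bound at a scale
between $\nu^{1/2}$ and $\nu^{2/5}$. Thus uniformly smooth data imply
neither a power-law bound on the dissipation nor a viscosity-independent
bound in any Besov space of positive order. The construction adds one
Craik--Criminale wave of large amplitude to the cascade that produces
blow-up for the Euler equations.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

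Kolmogorov's theory of turbulence~\cite{K41} makes two predictions about a
fluid of small viscosity. The energy dissipated in a fixed time does not
vanish with the viscosity, and the velocity increments obey power laws whose
constants do not depend on it. Both predictions concern flows that create
their own small scales.

We study them for the Navier--Stokes equations without force on
$\T^3=\R^3/\Z^3$,
\begin{equation}\label{eq:NS}
 \partial_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,
 \qquad \diver u^\nu=0,\qquad u^\nu(0)=u_0^\nu,
\end{equation}
with data that converge in $C^\infty$ as $\nu\to0$. While the Euler solution
from the limiting datum is smooth, $u^\nu$ converges to it with all
derivatives~\cite{Kato,Masmoudi}, and the dissipation
$\nu\int\|\nabla u^\nu\|_{L^2}^2\dd t$ is $O(\nu)$. For later times the energy
inequality leaves two questions open. Must the dissipation vanish at least
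like some positive power of $\nu$? Must the solutions be bounded, uniformly in
$\nu$, in some space of positive fractional regularity? We answer both in the
negative.

The first question concerns the weak form of the dissipation anomaly. Drivas
and Eyink~\cite{DE} observed that measurements cannot distinguish a constant
dissipation from one that vanishes slowly, and proved that slow decay already
forces quasi-singularities of Onsager type. Recent simulations favor slow
decay~\cite{IDES}. A positive answer to the second question is the Kolmogorov
hypothesis under which Chen and Glimm~\cite{CG} pass to the inviscid limit.
Constantin and Vicol~\cite{CV} and Drivas and Nguyen~\cite{DN} use versions of
it restricted to an inertial range. See~\cite{Drivas} for a survey.

Earlier lower bounds in the literature use data or forces that are not
uniformly smooth. Jeong and Yoneda~\cite{JY1,JY2} obtained enhanced
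dissipation without force, from data that are unbounded in $C^\infty$. Bru\`e
and De Lellis~\cite{BDL} obtained a constant lower bound with forces bounded
in $C^\alpha$ for every $\alpha<1$, and the lower bound
$c\exp(-|\log\nu|^{2/3})$ with forces bounded in $W^{1,p}$ for every
$p<\infty$. Further constructions with rough forces are given
in~\cite{BCCDS,CP,Li}. As~\cite{BDL} points out, a result for uniformly smooth
data and forces requires a singularity of the Euler equations.

Such singularities have now been constructed by OpenAI~\cite{OpenAI} (see the
exposition~\cite{Zheng}) and by Alp\"oge, Buckmaster and
Coiculescu~\cite{ABC}, following the layered constructions of C\'ordoba and
Mart\'inez-Zoroa~\cite{CMZ}. A singularity gives no useful rate by itself. The
usual comparison of $u^\nu$ with the Euler solution ends when
$\int\|\nabla u\|_\infty\dd t$ reaches the order of $|\log\nu|$. Moreover, a
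wave of frequency $\lambda$ in~\cite{ABC} has amplitude about
$\lambda^{-5/4}$, so its energy is a power of the viscosity that would damp it.

\begin{theorem}\label{thm:main}
Let $\omega:(0,1)\to(0,\infty)$ satisfy $\omega(\nu)\to\infty$ as $\nu\to0$.
There are $T_*>0$, a divergence-free $u_0\in C^\infty(\T^3;\R^3)$ and, for
every small $\nu>0$, a divergence-free $u_0^\nu\in C^\infty(\T^3;\R^3)$ and a
time $T_\nu$, with
\[
 u_0^\nu\to u_0\quad\hbox{in }C^m\hbox{ for every }m,\qquad T_\nu\to T_*
 \qquad(\nu\to0),
\]
such that the solution of \eqref{eq:NS} is smooth on $[0,T_\nu]\times\T^3$ and
\begin{equation}\label{eq:main1}
 \nu\int_0^{T_\nu}\|\nabla u^\nu(t)\|_{L^2}^2\dd t\ge|\log\nu|^{-\omega(\nu)}.
\end{equation}
Moreover, there is $h_\nu\in\R^3$ with $\nu^{1/2}\le|h_\nu|\le\nu^{2/5}$ and
\begin{equation}\label{eq:main2}
 \int_0^{T_\nu}\|u^\nu(t,\cdot+h_\nu)-u^\nu(t,\cdot)\|_{L^1}\dd t
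 \ge|\log\nu|^{-\omega(\nu)}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
There are $T>0$ and data $u_0^\nu$ converging in $C^\infty(\T^3)$ such that
any Leray--Hopf solutions of \eqref{eq:NS} satisfy, as $\nu\to0$,
\[
 \nu^{-\alpha}\cdot\nu\int_0^T\|\nabla u^\nu\|_{L^2}^2\dd t\to\infty,\qquad
 \|u^\nu\|_{L^1(0,T;B^\alpha_{1,\infty})}\to\infty
 \qquad\hbox{for every }\alpha>0.
\]
\end{corollary}

The second limit excludes a uniform bound in $L^q_tB^\alpha_{p,\infty}$,
$L^q_tH^\alpha$ or $L^q_tC^\alpha$ for all $p,q\ge1$ and $\alpha>0$. The
separation $|h_\nu|$ is much larger than the Kolmogorov length $\nu^{3/4}$.

\begin{remark}
We do not prove the zeroth law of turbulence, which asks for a positive
constant on the right of \eqref{eq:main1}. Our data are chosen carefully and
depend on $\nu$. The theorem excludes estimates in terms of smooth norms of
the data, but it does not contradict the conjecture in~\cite{Drivas} on
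generic data.
\end{remark}

\begin{remark}
The dependence on $\nu$ can be moved into a force. The time $T_*$ is the
lifespan of the Euler solution $u$ from $u_0$. Let $\chi(t)$ increase smoothly
from $0$ to $1$ on $[0,T_*/2]$, and put $w=u^\nu-u$. Then $u+\chi w$ starts
from the fixed datum $u_0$, equals $u^\nu$ after $T_*/2$, and solves the
Navier--Stokes equations with the force
$\chi'w-\chi(1-\chi)w\cdot\nabla w-\nu(1-\chi)\Delta u$. This force tends to
zero in $C^\infty$. Since the dissipation before $T_*/2$ is $O(\nu)$, this
improves the rate $\exp(-|\log\nu|^{2/3})$ of~\cite{BDL} as well as the
regularity of the force.
\end{remark}

\subsection{A last wave near the viscous scale}
A short wave with wave vector $\kappa$ and amplitude $\ba\perp\kappa$, carried
by a flow with velocity gradient $M(t)$, obeys the equations of Craik and
Criminale~\cite{CC},
\begin{equation}\label{eq:CC}
 \kappa_t=-M^T\kappa,\qquad
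 \ba_t=-M\ba+2\frac{\kappa\cdot M\ba}{|\kappa|^2}\kappa .
\end{equation}
We stop the cascade of~\cite{ABC} after finitely many steps and call the
resulting velocity $U$ the \emph{parent}. Its size and frequency are bounded
by a number $D$. By letting the last step run longer, we arrange that
\eqref{eq:CC} over $U$ has a gain $e^L$, where $L$ is a small power of $D$.

We then add a wave whose final amplitude $A$ is a negative power of $D$, and
whose frequency is $\lambda\approx(A/\nu)^{1/2}$. It dissipates an energy of
about $\nu\lambda^2A^2\approx A^3$, up to powers of $D$. Its initial amplitude
is $Ae^{-L}$, which is small in $C^\infty$ as soon as $L$ is much larger than
$|\log\nu|$. Hence $D$ and $1/A$ can be taken to be powers of $|\log\nu|$.

\subsection{Correcting the mean flow}
The wave exerts a Reynolds stress of size $A^2$. If the response were computed
forward in time, the parent could amplify it by the exponential of a power of
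$D$. The key idea of~\cite{OpenAI,ABC} avoids this loss. The pressure Hessian
of the parent is bounded above, so the linearized equations are coercive when
the particle displacement is prescribed at both ends of the time interval.
Solving this endpoint problem selects the initial velocity and costs only a
power of $D$.

Here $\lambda A^2$ is very large. The correction of the mean flow therefore
shifts the phase by many periods, and we cannot transport the phase by the
parent. We use the Lagrangian coordinates of the unknown mean flow instead. An
iteration in analytic norms then gives a residual that is exponentially small
in a large power of $D$.

\subsection{Removing the residual}
The new wave has shear $\lambda A$, and its pressure Hessian has no useful
upper bound. Gronwall's inequality would lose $\exp(\lambda A)$, which our
residual cannot absorb. We treat the phase as an independent variable. One
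large term remains in the linearized equations, namely the transport of the
phase by the error in the mean flow. A change of unknown cancels it. The other
terms created by the wave lose one derivative with a coefficient of size $A$,
and a slowly decreasing radius of analyticity absorbs them. The loss is then
exponential only in a fixed power of $D$.

Section~\ref{sec:parent} constructs the parents. Section~\ref{sec:wave} states
the theorem on the last wave, which is proved in
Sections~\ref{sec:wave}--\ref{sec:limit}. Section~\ref{sec:limit} also deduces
Theorem~\ref{thm:main}.

\subsection*{Conventions}
We write $(\nabla u)_{ij}=\partial_ju_i$ and $a\otimes b=ab^T$. Inequalities
between matrices are inequalities of quadratic forms. The \emph{pressure} and
\emph{residual} of a divergence-free field $U$ are defined by
$\Delta p_U=-\operatorname{tr}(\nabla U)^2$ and
$R=U_t+U\cdot\nabla U+\nabla p_U$. The letter $C$ denotes absolute constants.
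From Section~\ref{sec:wave} on, $X\lesssim Y$ means $X\le D^CY$. For a function
of the phase $s\in\R/\Z$, $\langle f\rangle$ is the average, and
$\partial_s^{-1}$ is the primitive of zero average. For $a\in\mathbb C^3$,
$|a|_\T$ is the distance from $\Ree a$ to $\Z^3$. Equations that contain time
derivatives hold for almost every time.

\subsection{Provenance}
The parents are those of~\cite{ABC}. Subsection~\ref{sec:quoted} states what we
use from that paper, and Lemma~\ref{lem:long} repeats one step of its proof
with a different final time. The endpoint problem is due to~\cite{OpenAI,ABC},
and the role of the upper bound on the pressure Hessian goes back to
Brenier~\cite{Brenier}. From~\cite{OpenAI}, as presented in~\cite{Zheng}, we
also take the use of an endpoint problem for the early history of the wave, and
the plan of a long expansion followed by an exact correction with an
independent phase.

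Cheverry~\cite{Cheverry} showed that strong oscillations require a corrected
phase. Our coordinates resemble those of Andrews and McIntyre~\cite{AM}, and
our change of unknown is a version of Alinhac's~\cite{Alinhac}. The iteration
on shrinking strips follows Neishtadt~\cite{Neishtadt}, and the exponential
weights follow Foias and Temam~\cite{FT}. The new result is
Theorem~\ref{thm:wave}, which treats viscous waves whose amplitude is
independent of their frequency.

\subsection{AI statement}
This paper was written by an AI model. Its proofs have not been formalized.

\section{Parents with an exponential gain}\label{sec:parent}

The later sections use only the following properties of the parent.

\begin{definition}\label{def:amp}
Let $D\ge2$, $L\ge1$ and $S\le1$. A smooth divergence-free field $U$ on
$[0,S]\times\T^3$, with flow $X$, deformation $F_0=\nabla_aX$ and residual $R$,
is a \emph{$(D,L)$-amplifier} if the following hold.
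\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=*]
\item The frequencies of $U$ are at most $D$, and $|U|\le D$,
$|F_0^{\pm1}|\le D$, $|R|\le1$.
\item $\nabla^2p_U-\nabla R\le\Id$.
\item There are a unit vector $k_*$, a time $t_0\in[0,S-1/D]$ and a continuous
nondecreasing function $\gamma$ on $[0,S]$, with $\gamma=e^{-L}$ on $[0,t_0]$
and $\gamma(S)=1$, with this property. For $M=\nabla U(t,X(t,0))$ and
$\kappa=F_0(t,0)^{-T}k_*$, all solutions $\ba\perp\kappa$ of \eqref{eq:CC}
satisfy
\[
 |\ba(t)|/\gamma(t)\le D|\ba(t')|/\gamma(t')\qquad(t_0\le t'\le t\le S),
\]
and some nonzero solution satisfies $|\ba(S)|\ge\frac12e^L|\ba(t_0)|$.
\end{enumerate}
\end{definition}

\subsection{Results from the Euler construction}\label{sec:quoted}
Let $(\kappa_p,\ba_p)$ be a nonzero solution of \eqref{eq:CC} over a smooth
trace-free matrix $B(t)$. Its \emph{frame} is $E_1=\kappa_p/|\kappa_p|$,
$E_2=\ba_p/|\ba_p|$, $E_3=E_1\times E_2$. Its \emph{strength} is
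$\sigma=|\ba_p||\kappa_p|$, its \emph{coupling} is $\mathsf c=E_1\cdot BE_2$,
and its \emph{ratio} is $\varepsilon=E_3\cdot BE_2/\mathsf c$. The next
statement collects Lemmas 2.5--2.7, Proposition 2.8 and the estimate of the
comparison error in Subsection 6.2 of~\cite{ABC}.

\begin{proposition}[\cite{ABC}]\label{prop:ode}
There is an absolute $C_0\ge1$ with the following property. Evaluate
$\sigma,\mathsf c,\varepsilon$ at a time $t_0$ and suppose they are positive.
Put $\mathsf r=\sqrt{2\sigma\mathsf c}$ and $\tau=\mathsf r(t-t_0)$. On the
interval $0\le\tau\le T$, where $T\ge2$, let
$M=B+\ba_p\otimes\kappa_p+\mathsf E$ with $\mathsf E$ continuous. Suppose that
\begin{equation}\label{eq:small}
 C_0\varepsilon\le1,\qquad C_0T^{C_0}\mathsf e\le\varepsilon,\qquad
 \mathsf e=\frac{T}{\mathsf r}\,
 \frac{\|B\|_\infty^2+\|B_t\|_\infty}{\mathsf c\varepsilon}
 +\frac{\|B\|_\infty}{\mathsf r}+\frac{\|\mathsf E\|_\infty}{\mathsf c}.
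\end{equation}
Let $(\kappa,\ba)$ solve \eqref{eq:CC} over $M$, with $\kappa(t_0)$ along $E_3$
and $\ba(t_0)$ along $E_2-(\mathsf r/\sigma)E_1$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item There is a continuous function $a_{\rm ref}(\tau)$, depending only on
$\varepsilon$, with $a_{\rm ref}(0)=1$. It increases on $[0,\tau_m]$, where
$2\le\varepsilon\tau_m\le3$, and
$\log a_{\rm ref}(\tau_m)\ge\varepsilon^{-1/2}-1$. A constant multiple of
$|\ba|$ lies between $e^{-\varepsilon}a_{\rm ref}$ and
$e^{\varepsilon}a_{\rm ref}$. Every solution $\mathbf b\perp\kappa$ satisfies
$|\mathbf b(t)|/|\ba(t)|\le C(\sigma/\mathsf r)|\mathbf b(t')|/|\ba(t')|$ for
$t'\le t$.
\item Let $0<\varepsilon_+\le\varepsilon/32$ and
$T\ge2(\varepsilon\varepsilon_+)^{-1/2}$. At some
$\tau\in[\tau_m,2(\varepsilon\varepsilon_+)^{-1/2}]$, the wave $(\kappa,\ba)$
over $M$ has ratio $\varepsilon_+$, coupling in $[\mathsf c/2,2\mathsf c]$, and
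strength within an absolute factor of
$(\varepsilon\varepsilon_+)^{-1/2}|\kappa(t_0)|\max|\ba|$.
\end{enumerate}
\end{proposition}

We next recall the cascade, from Subsection 1.5, Theorem 7.1 and Section 8
of~\cite{ABC}. It depends on a nondecreasing function $\mathcal B$ on the
positive integers, which must exceed a fixed function and is otherwise
arbitrary, and on a large number $N$. There are nondecreasing integers
$q_j\to\infty$ and an absolute integer $b\ge1$ such that, with
$\KK(s)=320b(s+1)$ and $\KK_j=\KK(q_j)\ge640$,
\begin{equation}\label{eq:schedule}
 \lambda_0=N,\quad\lambda_j=\lambda_{j-1}^{\KK_j},\quad
 \mathcal B(q_{j+1})\le\lambda_{j-1},\quad
 L_j:=4\log\lambda_{j+1},\quad L_{j+1}\le(\log\lambda_{j-1})^2.
\end{equation}
There are times $t_j\uparrow T_*$ with $t_{j+1}\le t_j+\tau_j$, where
$\tau_j=\lambda_{j-1}^{-1/8}L_{j+1}^3$. There are smooth odd divergence-free
fields $U_j$ on $[0,S_j]$, where $S_j=t_j+2\tau_j\le1$. The data $U_j(0)$
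converge in $C^\infty$ to a field $u_0$ whose Euler solution has lifespan
$T_*$. For $j\ge2$ the field $U_j$, its flow $X_j$ and its residual $R_j$
satisfy:
\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item The frequencies of $U_j$ are at most $2\lambda_j^5$, and
$|U_j|\le\lambda_j$, $|(\nabla X_j)^{\pm1}|\le\lambda_j$,
$|R_j|\le\lambda_{j+1}^{-3}$, $|\nabla U_j|\le\lambda_j^9$,
$|\partial_t\nabla U_j|\le\lambda_j^{18}$.
\item $\nabla^2p_{U_j}\le(2/N)\Id$ and
$\|U_j(0)-U_{j-1}(0)\|_{C^{q_j}}\le\lambda_j^{-1}$.
\item For $t\ge t_j$,
$\nabla U_j(t,0)=\nabla U_{j-1}(t,0)+\chi_j\ba_j\otimes\kappa_j+\mathsf E_j$
with $|\mathsf E_j|\le\lambda_j^{-1/4}$. Here $(\kappa_j,\ba_j)$ is the wave of
Proposition~\ref{prop:ode} over $\nabla U_{j-1}(t,0)$, started at $t_j$, with
$|\kappa_j(t_j)|=\lambda_j$ and $\max|\ba_j|=\lambda_j^{-3/4}$. The cutoff
$\chi_j$ equals one for $\tau\ge1$.
\end{enumerate}
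Write $\mu=\lambda_{j-1}$. In (P3) the matrix $B$ is $\nabla U_{j-2}(t,0)$. By
item 2 in the proof of~\cite[Theorem 7.1]{ABC}, the parameters at $t_j$ and the
suprema over $[t_j,S_{j-1}]$ satisfy
\begin{equation}\label{eq:stepdata}
 \begin{gathered}
 \varepsilon=L_j^{-2},\qquad \pi\le\mathsf c\le4\pi,\qquad
 C^{-1}\mu^{1/8}\le\mathsf r\le C\mu^{1/8}L_j,\\
 \|B\|_\infty\le\mu^{1/32},\qquad\|B_t\|_\infty\le\mu^{1/16},\qquad
 \|\mathsf E\|_\infty\le\mu^{-1/4}.
 \end{gathered}
\end{equation}

\subsection{Lengthening the last step}
The ratio of a wave decreases with time, and a smaller ratio gives its
successor a larger gain. We therefore follow wave $j$ for longer. Put
$c_0=1/(64(C_0+1))$.

\begin{lemma}\label{lem:long}
For large $j$, step $j$ of the cascade can be carried out with the final time
$\widetilde S_j=t_j+\mu^{c_0-1/8}$ in place of $S_j$. It gives a smooth odd
divergence-free field $\widetilde U_j$ that satisfies \textup{(P1)--(P3)} on
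$[0,\widetilde S_j]$, and \eqref{eq:small} holds on $[t_j,\widetilde S_j]$.
\end{lemma}
\begin{proof}
Step $j$ consists of items 1--6 in the proof of~\cite[Theorem 7.1]{ABC}. It
applies the results of~\cite[Section 5]{ABC}, which hold on any interval of
length at most one. The final time enters in three places.

Item 1 requires that the final time be at most $S_{j-1}$. This holds because
\[
 S_{j-1}-t_j\ge\tau_{j-1}\ge\lambda_{j-2}^{-1/8}\ge\mu^{-1/5120}.
\]
Item 2 requires \eqref{eq:small}. The new normalized length satisfies
$C^{-1}\mu^{c_0}\le T\le C\mu^{c_0}L_j$, and \eqref{eq:stepdata} gives
$\mathsf e\le CL_j^2\mu^{c_0-1/16}$. Thus
$T^{C_0}\mathsf e/\varepsilon\le CL_j^C\mu^{-3/64}$, which tends to zero by
\eqref{eq:schedule}. Item 3 bounds the error of the time cutoff, and requires
only that the interval be long enough. It applies because
$\widetilde S_j\ge S_j$ for large $j$.

Items 4--6 use the conclusions of these three items and do not otherwise
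involve the final time. They give (P1)--(P3).
\end{proof}

\begin{proposition}\label{prop:amp}
For large $j$ there is $S\in[t_j,\widetilde S_j]$ such that $\widetilde U_j$,
restricted to $[0,S]$, is a $(D,L)$-amplifier with
\[
 D=\lambda_j^6,\qquad L\ge\lambda_{j-1}^{c_0/3},\qquad
 \|R\|_\infty\le D^{-\KK_j/2}.
\]
\end{proposition}
\begin{proof}
Property (P1) gives (A1) and the bound on $R$. Bernstein's inequality gives
$|\nabla R|\le C\lambda_j^5\lambda_{j+1}^{-3}$, so (P2) gives (A2).

Apply Proposition~\ref{prop:ode}(b) to wave $j$ with
$\varepsilon_+=\mu^{-c_0}$. It gives a time $t_0$ with
$1<\tau\le2L_j\mu^{c_0/2}$, which lies in the first half of
$[t_j,\widetilde S_j]$. At $t_0$, wave $j$ has ratio $\mu^{-c_0}$, coupling in
$[\pi/2,8\pi]$, and strength between $C^{-1}\lambda_j^{1/4}$ and
$\lambda_j^{1/2}$.

Now apply the proposition again, starting at $t_0$, with
$M=\nabla\widetilde U_j(t,0)$ and $B=\nabla U_{j-1}(t,0)$. Take $T$ to be the
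new value of $\tau_m$, so that $T\le3\mu^{c_0}$. The new rate satisfies
$C^{-1}\mu^{80}\le\mathsf r\le C\lambda_j^{1/4}$. Hence
$S=t_0+\tau_m/\mathsf r$ satisfies $t_0+1/D\le S\le\widetilde S_j$. By (P1) and
(P3),
\[
 \mathsf e\le C\bigl(\mu^{2c_0+18-80}+\mu^{9-80}+\mu^{-160}\bigr)\le\mu^{-60},
\]
so \eqref{eq:small} holds. The flow fixes the origin, since $\widetilde U_j$ is
odd. Let $k_*$ be the unit vector along $F_0(t_0,0)^TE_3(t_0)$. Put
$L=\log a_{\rm ref}(\tau_m)\ge\mu^{c_0/2}-1$, and put
$\gamma=e^{-L}a_{\rm ref}$ on $[t_0,S]$. Part (a) gives (A3).
\end{proof}

\section{A wave over an unknown mean flow}\label{sec:wave}

The next theorem places a viscous wave over an arbitrary amplifier. Its
amplitude $A$ need only be small compared with powers of $1/D$, while its
frequency may be exponentially large in $L$.

\begin{theorem}\label{thm:wave}
There is an absolute constant $C_*$ with the following property. Let $U$ be a
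$(D,L)$-amplifier on $[0,S]$, and let $A,\nu>0$ satisfy
\begin{equation}\label{eq:hyp}
 A\le D^{-C_*},\qquad\|R\|_\infty\le A^2,\qquad e^{-L}\le\nu\le A^5.
\end{equation}
Then the Navier--Stokes equations with viscosity $\nu$ have a smooth solution
$u$ on $[0,S]\times\T^3$ with
\begin{equation}\label{eq:data}
 \|u(0)-U(0)\|_{C^m}\le C_mD^{C_*(m+1)}\bigl(A^2+\nu^{-m}e^{-L}\bigr)
 \qquad(m\ge0),
\end{equation}
where $C_m$ depends only on $m$. For some $h$ with
$\nu^{1/2}\le|h|\le\nu^{2/5}$,
\begin{equation}\label{eq:lower}
 \nu\int_0^S\|\nabla u\|_{L^2}^2\dd t\ge A^4,\qquad
 \int_0^S\|u(t,\cdot+h)-u(t,\cdot)\|_{L^1}\dd t\ge A^2.
\end{equation}
\end{theorem}

\subsection{Choice of parameters}
Let $\kk\in\Z^3$ be a lattice point nearest to $2(A/\nu)^{1/2}k_*$. Put
$\lambda=|\kk|$ and $k=\kk/\lambda$. By \eqref{eq:hyp},
\begin{equation}\label{eq:lambda}
 A\le\nu\lambda^2\le9A,\qquad A^{-2}\le\lambda\le\nu^{-1}\le e^L,\qquad
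 |k-k_*|\le A.
\end{equation}
Lemmas~\ref{lem:analytic}, \ref{lem:endpoint}, \ref{lem:trans}
and~\ref{lem:weights} provide absolute exponents $C_1\le C_2\le C_3\le C_4$.
These depend on none of the choices that follow. Set
\begin{equation}\label{eq:par}
 \Gamma=D^{C_4},\qquad n=\lceil\Gamma+20L\rceil,\qquad\mm=nD^{C_3},\qquad
 \rho=\frac1{3\mm},\qquad\delta=\frac{\rho}{2n}.
\end{equation}
Here $\Gamma$ bounds the growth rate of errors, $n$ is the number of
iterations, $1/\mm$ is the width of the envelope, and $\rho$ is a radius of
analyticity. Equation~\eqref{eq:CC} gives $|\ba_t|\le|M||\ba|$, so (A3) implies
$L\le1+\|\nabla U\|_\infty$. Therefore
\begin{equation}\label{eq:n}
 n+\mm+\rho^{-1}+\delta^{-1}\lesssim1,\qquad\lambda^{20}e^\Gamma\le e^n.
\end{equation}
The constant $C_*$ is chosen last. It makes each of the finitely many
quantities below that are $\lesssim A$ smaller than the negative powers of $D$
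with which we compare it.

\begin{lemma}\label{lem:analytic}
The map $X-a$ extends holomorphically to $|\Imm a|<D^{-C_1}$. There $X-a$,
$X_t$, $F_0^{\pm1}$, $\partial_tF_0$ and their first derivatives in $a$ are
$\lesssim1$, and $|R\circ X|\lesssim\|R\|_\infty$.
\end{lemma}
\begin{proof}
The fields $U$ and $R$ are trigonometric polynomials of degree at most $2D$. On
$|\Imm x|\le1/D$, therefore, $U$ and its first two derivatives are
$\lesssim1$, and $|R|\le C\|R\|_\infty$. For real $a$ and $b$, the difference
$e=X(t,a+ib)-X(t,a)$ solves $e_t=\nabla U(t,X(t,a))e+O(D^C|e|^2)$ as long as
$|e|\le1/D$. The linear part has propagator $F_0(t)F_0(t')^{-1}$, of norm at
most $D^2$. Thus $|e|\le D|b|+D^C\sup|e|^2$. By continuity, $|e|\le2D|b|$ when
$|b|$ is at most a fixed negative power of $D$. Solutions of a holomorphic
differential equation depend holomorphically on their data. Cauchy's
inequalities on a smaller strip and $\det F_0=1$ give the remaining bounds.
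\end{proof}

\subsection{Lagrangian coordinates of the mean flow}
Let $\beta(t,a)$ be divergence free, and let $\Phi$ be its flow. The mean
velocity and its flow are
\[
 \bar u=U+(F_0\beta)\circ X^{-1},\qquad Y=X\circ\Phi .
\]
Put $F=\nabla_aY$ and $G=F^{-1}F^{-T}$, and from now on write
$M=F_tF^{-1}=(\nabla\bar u)\circ Y$. A \emph{profile} is a function $f(t,a,s)$
with $(a,s)\in\T^4$. Define
\[
 f^\natural(t,Y(t,a))=f(t,a,\kk\cdot a),\qquad
 \partial=\nabla_a+\kk\,\partial_s,\qquad\bd=F^{-T}\partial .
\]
Then $\nabla f^\natural=(\bd f)^\natural$ and
$(\partial_t+\bar u\cdot\nabla)f^\natural=(f_t)^\natural$. The operators
$\bd_i$ commute. Since $\det F=1$, the Piola identity shows that they are
skew-adjoint on $L^2(\T^4)$. Writing $\bd^2=\sum_i\bd_i^2$, we also have
\begin{equation}\label{eq:piola}
 \bd\cdot(Fz)=\partial\cdot z,\qquad(Fz)\cdot\bd=z\cdot\partial,\qquad
 \bd^2f=\partial\cdot(G\partial f),\qquad[\partial_t,\bd_i]=-M_{ji}\bd_j.
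\end{equation}

Given a profile $y$ with $k\cdot y=0$ and $\langle y\rangle=0$, define the
oscillation $W$ by
\begin{equation}\label{eq:z}
 z=-\lambda^{-1}\partial\times\partial_s^{-1}(k\times y)
  =y-\lambda^{-1}\nabla_a\times\partial_s^{-1}(k\times y),\qquad W=Fz .
\end{equation}
Then $\partial\cdot z=0$ and $\langle z\rangle=0$. Consequently advection by
$W$ contains no factor $\lambda$:
\begin{equation}\label{eq:adv}
 W\cdot\bd=z\cdot\nabla_a-\bigl(\partial_s^{-1}\nabla_a\cdot z\bigr)\partial_s .
\end{equation}

\subsection{The mean and oscillatory equations}
Take the velocity $\bar u+W^\natural$ and the pressure
$\bar p+\lambda^{-1}q^\natural$, where $\bar p=p_U+\bar q\circ X^{-1}$ and
$\langle q\rangle=0$. Their error in the Navier--Stokes equations is
$r^\natural$, where $r=\bar r+r^*$ and, with
$\Sigma=\langle W\cdot\bd W\rangle$,
\begin{align}
 \bar r&=(\bar u_t+\bar u\cdot\nabla\bar u+\nabla\bar p-\nu\Delta\bar u)\circ Y
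        +\Sigma,\notag\\
 r^*&=W_t+MW+W\cdot\bd W-\Sigma+\lambda^{-1}\bd q-\nu\bd^2W.\label{eq:rstar}
\end{align}
Both equations have the same linear part,
\[
 \mathcal Lv=K_0v_t+B_0v,\qquad K_0=F_0^TF_0,\qquad B_0=2F_0^T\partial_tF_0 .
\]
Indeed, with $x=(\beta,y,q)$,
\begin{equation}\label{eq:system}
 F_0^T(\bar r\circ\Phi^{-1})=\mathcal L\beta+\nabla_a\bar q-\bar{\mathcal N}(x),
 \qquad F^Tr^*=\mathcal Ly+kq_s-\mathcal N^*(x),
\end{equation}
where $G_0=K_0^{-1}$ and
\begin{align*}
 \bar{\mathcal N}&=-F_0^T\Bigl[R\circ X+\beta\cdot\nabla_a(F_0\beta)
   +\Sigma\circ\Phi^{-1}
   -\nu\nabla_a\cdot\bigl(G_0\nabla_a(X_t+F_0\beta)\bigr)\Bigr],\\
 \mathcal N^*&=\mathcal Ly-F^T(Fz_t+2F_tz)-\lambda^{-1}\nabla_aq
   -F^T\bigl(W\cdot\bd W-\Sigma-\nu\bd^2W\bigr).
\end{align*}
The profile $\mathcal N^*$ has zero average.

\section{The endpoint problem on a complex strip}\label{sec:endpoint}

We invert $\mathcal L$ under each of the two constraints. One argument covers
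both. In the first case $\mathcal H=L^2(\T^3;\mathbb C^3)$, $\mathcal H_0$
consists of the divergence-free fields, and $\mathcal L_c$ has the
coefficients of $\mathcal L$ translated by $c\in\mathbb C^3$. In the second
case $\mathcal H=\mathbb C^3$, $\mathcal H_0=k^\perp$, and $\mathcal L_c$ has
the coefficients evaluated at $a=c$. Let $\Pi$ be the orthogonal projection
onto $\mathcal H_0$.

\subsection{Coercivity and the mean}

\begin{lemma}\label{lem:endpoint}
Let $|\Imm c|<D^{-C_2}$ and $f\in L^\infty(0,S;\mathcal H)$. There is a unique
Lipschitz function $v:[0,S]\to\mathcal H_0$ with
\[
 \Pi\mathcal L_cv=\Pi f,\qquad\int_0^Sv\dd t=0 .
\]
It satisfies $\|v\|_{L^\infty\mathcal H}+\|v_t\|_{L^\infty\mathcal H}
\lesssim\|f\|_{L^\infty\mathcal H}$, and the solution operator is holomorphic
in $c$.
\end{lemma}
\begin{proof}
First let $c$ be real. Write $v=\eta_t$ with $\eta\in H^1_0(0,S;\mathcal H_0)$,
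and put $\xi=F_0\eta$. Differentiating $X_{tt}=(R-\nabla p_U)\circ X$ in $a$
gives $\partial_t^2F_0=-HF_0$, where $H=(\nabla^2p_U-\nabla R)\circ X$. Hence
$\mathcal Lv=F_0^T(\xi_{tt}+H\xi)$. The weak form of the equation is
\[
 \int_0^S\bigl[(\xi_t,\xi'_t)-(H\xi,\xi')\bigr]\dd t=-\int_0^S(f,\eta')\dd t
 \qquad(\xi'=F_0\eta',\ \eta'\in H^1_0(0,S;\mathcal H_0)).
\]
By (A2) and Poincar\'e's inequality on an interval of length at most one, the
real part of the left side at $\eta'=\eta$ is at least
$\frac12\int\|\xi_t\|^2\dd t\gtrsim\int\|v\|^2\dd t$. The Lax--Milgram theorem
gives a unique solution, with
$\|v\|_{L^2\mathcal H}\lesssim\|f\|_{L^2\mathcal H}$.

The operator $\Pi K_0$ on $\mathcal H_0$ is smooth in time and has an inverse
of norm at most $D^2$. Thus $v_t=(\Pi K_0)^{-1}\Pi(f-B_0v)$. This bounds $v_t$
in $L^2\mathcal H$, then $v$ in $L^\infty\mathcal H$ because its integral
vanishes, and then $v_t$ in $L^\infty\mathcal H$.

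For complex $c$, Lemma~\ref{lem:analytic} shows that the coefficients of
$\mathcal L_c-\mathcal L_{\Ree c}$ are $\lesssim|\Imm c|$. A Neumann series
gives the inverse and its bound when $C_2$ is large. The inverse of a
holomorphic family of operators is holomorphic.
\end{proof}

\begin{lemma}\label{lem:mean}
Let $f(t,a)$ be bounded and holomorphic on $|\Imm a|<\rho'\le D^{-C_2}$. There
is a divergence-free field $\beta=\bar{\mathcal S}f$, linear in $f$, such that
$f-\mathcal L\beta$ is a gradient and, for $0<\delta'<\rho'$,
\[
 \sup_{|\Imm a|<\rho'-\delta'}(|\beta|+|\beta_t|)\lesssim(\delta')^{-3}\sup|f|.
\]
\end{lemma}
\begin{proof}
Let $\beta_c$ be the solution in the first case of Lemma~\ref{lem:endpoint},
with source $f(\cdot+c)$, and let $\beta=\beta_0$. For real $c$, uniqueness
gives $\widehat\beta_c(\zeta)=e^{2\pi i\zeta\cdot c}\widehat\beta(\zeta)$. Both
sides are holomorphic in $c$, so this holds for $|\Imm c|<\rho'$. The Fourier
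coefficients of $\beta$ and $\beta_t$ are therefore
$\lesssim e^{-2\pi\rho'|\zeta|}\sup|f|$. Summing them gives the bound.
\end{proof}

\subsection{The transverse equation}
The oscillation must be exponentially small at time zero, so we measure it
relative to $\gamma$. Sources before $t_0$ are treated by the endpoint problem,
and sources after $t_0$ by forward integration.

\begin{lemma}\label{lem:trans}
The following hold on $|\Imm a|<D^{-C_3}$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item At each $a$ there is a linear map $f\mapsto y$, holomorphic and periodic
in $a$, such that $y\perp k$ is Lipschitz in time, $f-\mathcal Ly$ is parallel
to $k$, and
\[
 |y(t)|+|y_t(t)|\lesssim e^{D^{C_3}|a|_\T}\gamma(t)\,\|f/\gamma\|_{L^\infty(0,S)}.
\]
\item There is a holomorphic periodic field $\mathbf y(t,a)\perp k$, real for
real $a$, such that $\mathcal L\mathbf y$ is parallel to $k$ and
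$|\mathbf y|+|\mathbf y_t|\lesssim e^{D^{C_3}|a|_\T}\gamma(t)$. For some
$\ell\gtrsim1$ with $\ell\le1/D$, it satisfies $|\mathbf y|\ge D^{-4}$ when
$S-\ell\le t\le S$ and $|a|\le\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ and $J_*$ be $3\times2$ matrices whose orthonormal columns span
$k^\perp$ and $k_*^\perp$, with $|J-J_*|\le CA$. For $y=J\tilde y$, the equation
$\Pi\mathcal Ly=\Pi f$ reads
\[
 \tilde y_t+\mathcal M\tilde y=(J^TK_0J)^{-1}J^Tf,\qquad
 \mathcal M=(J^TK_0J)^{-1}J^TB_0J.
\]
Let $\Psi_a$ be its propagator. Let $\mathcal M_*$ and $\Psi_*$ be the same
objects for $a=0$ and $J=J_*$. The homogeneous solutions of the latter system
correspond to the solutions $\ba=F_0J_*\tilde y$ of \eqref{eq:CC}. By (A3),
$|\Psi_*(t,t')|\le D^3\gamma(t)/\gamma(t')$ for $t_0\le t'\le t$, and
$|\Psi_*(S,t_0)e|\ge D^{-3}e^L$ for some real unit vector $e$.

For $\Ree a\in[-\frac12,\frac12]^3$ we have
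$|\mathcal M-\mathcal M_*|\lesssim|a|+A$. In the iterated Duhamel formula the
intermediate values of $\gamma$ cancel, and we obtain
\begin{equation}\label{eq:dyson}
 |\Psi_a(t,t')-\Psi_*(t,t')|
 \le D^3\bigl(e^{D^C(|a|+A)}-1\bigr)\frac{\gamma(t)}{\gamma(t')}.
\end{equation}
In particular
$|\Psi_a(t,t')|\lesssim e^{D^{C_3}|a|_\T}\gamma(t)/\gamma(t')$ on the strip,
if $C_3$ is large.

For (i), split $f$ at the time $t_0$. Solve for the later part forward from
zero at $t_0$. Solve for the earlier part on $[0,S]$ by the second case of
Lemma~\ref{lem:endpoint}. This solution is
$\lesssim e^{-L}\|f/\gamma\|_\infty$, which suffices because
$\gamma\ge e^{-L}$.

For (ii), let $y^\flat=e^{-L}J\Psi_a(t,t_0)e$ for $t\ge t_0$, and
$y^\flat=e^{-L}Je$ for $t\le t_0$. Then $\Pi\mathcal Ly^\flat$ vanishes after
$t_0$ and is $\lesssim e^{-L}$ before. Subtract from $y^\flat$ the solution of
Lemma~\ref{lem:endpoint} with this source, and call the result $\mathbf y$. The
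subtracted term is $\lesssim e^{-L}\le A$. The lower bound follows from
\eqref{eq:dyson} at $(t,t')=(S,t_0)$ and the bound on $\mathbf y_t$.
\end{proof}

For a profile $f$ of zero average, apply (i) at each $(a,s)$, and put
$q=\partial_s^{-1}k\cdot(f-\mathcal Ly)$. We write $(y,q)=\mathcal S^*f$. Then
$\mathcal Ly+kq_s=f$ and $\langle y\rangle=0$.

\section{An approximate solution with exponentially small residual}\label{sec:approx}

Each application of $\mathcal S^*$ loses an exponential in the distance from
the origin. An analytic envelope pays for $n$ such losses. Define the leading
wave $x_0=(0,y_0,q_0)$ by
\[
 g(a)=\exp\Bigl(-\mm^2\sum_{i=1}^3\sin^2\pi a_i\Bigr),\qquad
 y_0=Ag\,\mathbf y\sin2\pi s,\qquad q_0=-\partial_s^{-1}k\cdot\mathcal Ly_0 .
\]
Thus $\mathcal Ly_0+k\partial_sq_0=0$. On $|\Imm a|\le1/\mm$ we have
$|g|\le Ce^{-4\mm^2|a|_\T^2}\le C'e^{-2\mm|a|_\T}$.

Let $\Omega_i=\{|\Imm(a,s)|<3\rho-i\delta\}$ and $\mm_i=\mm-iD^{C_3}$. For
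$0\le i\le n$ and holomorphic $x=(\beta,y,q)$ satisfying the constraints of
Section~\ref{sec:wave}, put
\[
 \|x\|_i=\sup_{[0,S]\times\Omega_i}
 \Bigl(|\beta|+\gamma^{-1}e^{\mm_i|a|_\T}\bigl(|y|+|y_t|+|q|\bigr)\Bigr).
\]
These norms decrease with $i$, and we allow complex-valued $x$. By
Lemma~\ref{lem:trans}(ii), $\theta:=A+2\|x_0\|_0\lesssim A$. For
$\mathcal N=(\bar{\mathcal N},\mathcal N^*)$ put
\[
 |\mathcal N|_i=\sup_{[0,S]\times\Omega_{i+1/2}}
 \bigl(|\bar{\mathcal N}|+\gamma^{-1}e^{\mm_i|a|_\T}|\mathcal N^*|\bigr).
\]

\begin{lemma}\label{lem:nonlinear}
If $0\le i\le n$ and $\|x\|_i,\|x'\|_i\le\theta$, then
\[
 |\mathcal N(x)|_i\lesssim A^2,\qquad
 |\mathcal N(x)-\mathcal N(x')|_i\lesssim A\|x-x'\|_i .
\]
Moreover $|F-F_0|+|F_t-\partial_tF_0|\lesssim A$ on $\Omega_{i+1/2}$.
\end{lemma}
\begin{proof}
We prove the first and last bounds for $\|x\|_i\le2\theta$. We pass from
$\Omega_i$ to $\Omega_{i+1/2}$ in a fixed number of equal steps, one for each
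derivative or composition. A derivative costs $C/\delta\lesssim1$ by Cauchy's
inequality. The weight changes by a bounded factor over a distance $\delta$,
since $\mm\delta\le1$. The operator $\partial_s^{-1}$ is bounded on each line
$\Imm s=\rm const$.

The maps $\Phi^{\pm1}$ move points by at most $2\theta$, which is much less
than $\delta$. So they are defined and holomorphic after one step. Since
$Y=X\circ\Phi$ and $Y_t=(X_t+F_0\beta)\circ\Phi$, the differences $Y-X$ and
$Y_t-X_t$ are $\lesssim A$. This gives the bound for $F$ and $F_t$. It also
gives $|F^{-1}|\lesssim1$, because $\det F=1$.

Put $\mathsf w=\gamma e^{-\mm_i|a|_\T}\le1$. By \eqref{eq:z} and
$\lambda^{-1}\le A$,
\[
 |z-y|+|z_t-y_t|+\lambda^{-1}|\nabla_aq|\lesssim A^2\mathsf w.
\]
Hence $|\mathcal Ly-F^T(Fz_t+2F_tz)|\lesssim A^2\mathsf w$. By \eqref{eq:adv},
$|W\cdot\bd W|+|\Sigma|\lesssim A^2\mathsf w$. By \eqref{eq:lambda},
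$\nu|\bd^2W|\lesssim\nu\lambda^2A\mathsf w\lesssim A^2\mathsf w$. This bounds
$\mathcal N^*$. In $\bar{\mathcal N}$ the first and last terms are
$\lesssim A^2$ by \eqref{eq:hyp}, and the other two are quadratic.

Flows depend holomorphically on parameters, so each value of $\mathcal N(x)$ is
holomorphic along complex lines in the ball $\|x\|_i<2\theta$. Apply Cauchy's
inequality on discs of radius $\theta\ge A$ centered on the segment from $x$ to
$x'$. This gives the Lipschitz bound.
\end{proof}

\begin{proposition}\label{prop:approx}
There are real $\beta,y,q,\bar q$ such that, on
$[0,S]\times\{|\Imm(a,s)|<2\rho\}$,
\begin{gather}
 |F-F_0|+|F_t-\partial_tF_0|\lesssim A,\qquad|\beta|+|z-y_0|\lesssim A^2,\qquad
 |z|+|z_t|+|q|\lesssim A\gamma(t),\label{eq:approx}\\
 |\bar r|+|r^*|\le e^{-2n}.\label{eq:residual}
\end{gather}
\end{proposition}
\begin{proof}
Define $x_{i+1}=x_0+(\bar{\mathcal S}\bar{\mathcal N}(x_i),
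\mathcal S^*\mathcal N^*(x_i))$ for $0\le i<n$. Lemmas~\ref{lem:mean}
and~\ref{lem:trans} bound $(\bar{\mathcal S},\mathcal S^*)$ from $|\cdot|_i$ to
$\|\cdot\|_{i+1}$ by a power of $D$ that does not depend on $i$. By
Lemma~\ref{lem:nonlinear} and induction,
\[
 \|x_{i+1}-x_0\|_{i+1}\lesssim A^2,\qquad\|x_{i+1}\|_{i+1}\le\theta,\qquad
 \|x_{i+1}-x_i\|_{i+1}\le e^{-3i}.
\]
For the last bound we used that the Lipschitz constant is $\lesssim A$, and
hence at most $e^{-3}$. All the operators preserve real fields.

Take $x=x_n$, with $\bar q$ from Lemma~\ref{lem:mean}. Since
$\Omega_{n+1}$ contains the strip of width $2\rho$, we obtain
\eqref{eq:approx}. The right sides of \eqref{eq:system} are the components of
$\mathcal N(x_{n-1})-\mathcal N(x_n)$, which is $\lesssim Ae^{-3(n-1)}$ on
$\Omega_{n+1/2}$. Composing the first with $\Phi$ and multiplying by the
inverse matrices gives \eqref{eq:residual}.
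\end{proof}

\section{From the approximate solution to an exact one}\label{sec:exact}

We now fix the fields of Proposition~\ref{prop:approx} and solve forward in
time. We look for a solution $u=\bar u+(W+v)^\natural$ with $v(0)=0$ and
$\bd\cdot v=0$. It suffices that
\begin{equation}\label{eq:v}
 \mathcal Av+v\cdot\bd v+r\quad\hbox{be a gradient }\bd q',\qquad
 \mathcal Av=v_t+Mv+W\cdot\bd v+v\cdot\bd W-\nu\bd^2v .
\end{equation}

For $\zeta=(\zeta_a,\zeta_s)\in\Z^3\times\Z$, define the Fourier multipliers
\[
 \Lambda(\zeta)=\Gamma+\rho|\zeta|,\qquad
 w(t,\zeta)=(1+\rho|\zeta|)^3e^{2\rho|\zeta|-t\Lambda(\zeta)}.
\]
With $\|\cdot\|$ the norm of $L^2(\T^4)$, put
\[
 \|f\|_{\mathcal X}=\sup_t\|wf\|+\|\Lambda^{1/2}wf\|_{L^2_tL^2},\qquad
 \|f\|_{\mathcal Y}=\|\Lambda^{-1/2}wf\|_{L^2_tL^2}.
\]
The weights $w$ and $\Lambda^{\pm1/2}w$ are admissible in the sense of
Appendix~\ref{app:weights}. By \eqref{eq:mult}, multiplication by a function
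bounded by $B$ on $|\Imm(a,s)|<\rho$ has norm $\lesssim B$ in each of them.
Since $|\zeta|\lesssim\Lambda$, a first derivative in $(a,s)$ maps $\mathcal X$
to $\mathcal Y$ with norm $\lesssim1$. By \eqref{eq:approx},
Lemma~\ref{lem:weights} applies to $F$.

\subsection{The linear equation over the mean flow}

\begin{lemma}\label{lem:oseen}
There is a linear map $f\mapsto V=\mathcal Rf$, with
$\|V\|_{\mathcal X}\lesssim\|f\|_{\mathcal Y}$, such that $V(0)=0$,
$\bd\cdot V=0$, and $V_t+MV-\nu\bd^2V-f$ is a gradient.
\end{lemma}
\begin{proof}
Let $\QQ$ be the projection onto gradients of Appendix~\ref{app:weights}. We
solve
\begin{equation}\label{eq:oseen}
 V_t-\nu\bd^2V+(\Id-2\QQ)MV=(\Id-\QQ)f,\qquad V(0)=0,
\end{equation}
by Fourier--Galerkin approximation. Test with $w^2V$ and use $w_t=-\Lambda w$.
The viscous term gives $\nu\Ree(wG\partial V,w\partial V)\ge0$, by
Lemma~\ref{lem:weights}. The same lemma then gives
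\[
 \tfrac12\partial_t\|wV\|^2+\|\Lambda^{1/2}wV\|^2
 \le\tfrac12\Gamma\|wV\|^2+D^C\|\Lambda^{-1/2}wf\|\,\|\Lambda^{1/2}wV\|.
\]
Since $\Lambda\ge\Gamma$, this bounds the approximations in $\mathcal X$. A weak
limit solves \eqref{eq:oseen}, and the same estimate without weights shows that
the solution is unique.

By \eqref{eq:piola} and $\diver\bar u=0$, we have
$\bd\cdot V_t=(\bd\cdot V)_t+\bd\cdot(MV)$. Also $\bd\cdot\QQ=\bd\cdot{}$. The
divergence of \eqref{eq:oseen} is therefore
$(\partial_t-\nu\bd^2)(\bd\cdot V)=0$, so $\bd\cdot V=0$. Finally,
$V_t+MV-\nu\bd^2V-f=\QQ(2MV-f)$.
\end{proof}

\subsection{Cancelling the shift of the phase}
Let $\bd\cdot V=0$ and $Z=F^{-1}V$. The term $V\cdot\bd W=Z\cdot\partial W$
contains $(\kk\cdot Z)W_s$. On the modes with $\zeta_s\ne0$, the identity
$\partial\cdot Z=0$ gives $|\kk\cdot\widehat Z|\le|\zeta_a||\widehat Z|$. The
same inequality is trivial when $|\zeta_a|>\lambda$. Let $Z^{\rm lo}$ consist
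of the remaining modes, those with $\zeta_s=0$ and $|\zeta_a|\le\lambda$. It is
divergence free, and
\begin{equation}\label{eq:high}
 \|W\cdot\bd V\|_{\mathcal Y}+\|(Z-Z^{\rm lo})\cdot\partial W\|_{\mathcal Y}
 \lesssim A\|V\|_{\mathcal X},
\end{equation}
where we used \eqref{eq:adv} for the first term.

The term $Z^{\rm lo}\cdot\partial W$ has a coefficient of size $\lambda A$. We
cancel it by moving the wave along the displacement that $Z^{\rm lo}$
generates. Put
\[
 \eta=\int_0^tZ^{\rm lo}\dd t',\qquad\xi=F\eta,\qquad
 \mathsf TV=W\cdot\bd\xi-\xi\cdot\bd W .
\]
As a bracket of divergence-free fields, $\mathsf TV$ is divergence free. It
vanishes at $t=0$.

\begin{lemma}\label{lem:shift}
We have $\mathcal A\mathsf TV+Z^{\rm lo}\cdot\partial W
=\mathcal EV+\lambda^{-1}\bd(\xi\cdot\bd q)$, where $\mathcal E$ is linear and
\[
 \|\mathcal EV\|_{\mathcal Y}\lesssim A\|V\|_{\mathcal X},\qquad
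 \|\mathsf TV\|_{\mathcal X}\lesssim\lambda\|V\|_{\mathcal X}.
\]
\end{lemma}
\begin{proof}
Write $\mathcal D=\partial_t+W\cdot\bd$ and
$\Theta=W\cdot\bd\xi=z\cdot\nabla_a(F\eta)$. Since
$\xi\cdot\bd=\eta\cdot\partial$,
\[
 [\mathcal D,\xi\cdot\bd]=Z^{\rm lo}\cdot\partial+(\mathsf TV)\cdot\bd .
\]
Using this in $\mathcal D(\xi\cdot\bd W)$ gives
\[
 \mathcal A\mathsf TV+Z^{\rm lo}\cdot\partial W
 =\mathcal D\Theta-\xi\cdot\bd(\mathcal DW)+(M-\nu\bd^2)\mathsf TV .
\]
By \eqref{eq:rstar},
$\mathcal DW=r^*+\Sigma-MW-\lambda^{-1}\bd q+\nu\bd^2W$. After substitution
the two terms $\pm M(\xi\cdot\bd W)$ cancel. Moreover
$(\xi\cdot\bd)\bd q=\bd(\xi\cdot\bd q)-(\bd\xi)^T\bd q$. We obtain the
identity, with
\begin{align*}
 \mathcal EV={}&(\mathcal D+M-\nu\bd^2)\Theta+(\xi\cdot\bd M)W
   -\lambda^{-1}(\bd\xi)^T\bd q\\
 &+\nu\bigl((\bd^2\xi)\cdot\bd W+2(\bd_i\xi)\cdot\bd\,\bd_iW\bigr)
   -\xi\cdot\bd(\Sigma+r^*).
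\end{align*}

We inspect the coefficients. The fields $\eta$, $\xi$, $M$ and $\Sigma$ do not
depend on $s$, so their derivatives produce no factor $\lambda$. Neither does
$\mathcal D$, by \eqref{eq:adv}. We have $\lambda^{-1}|\bd q|\lesssim A$ and
$|\bd r^*|\lesssim\lambda e^{-2n}\le A$. Each viscous term contains a factor
$z$ or $W$ and at most two factors $\lambda$, and $\nu\lambda^2\le1$. Thus
$\mathcal EV$ is a sum of derivatives of $\eta$ of order at most two and of
$\eta_t=Z^{\rm lo}$ of order at most one, with coefficients $\lesssim A$. The
one exception is the third derivative of $\eta$ in $\nu\bd^2\Theta$. Its
coefficient is $\lesssim\nu A$, and the extra derivative costs at most
$C\lambda$ because $\eta$ has frequencies at most $\lambda$. Hence
\[
 \|\mathcal EV\|_{\mathcal Y}\lesssim
 A\bigl(\|\Lambda^{3/2}w\eta\|_{L^2_tL^2}+\|\Lambda^{1/2}wZ\|_{L^2_tL^2}\bigr).
\]
Each Fourier mode satisfies
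$(\partial_t+\Lambda)(w\widehat\eta)=w\widehat Z^{\rm lo}$. Young's inequality
in time gives $\|\Lambda w\widehat\eta\|_{L^2_t}\le\|w\widehat Z\|_{L^2_t}$,
and the bound for $\mathcal E$ follows. The same equation gives
$\|\eta\|_{\mathcal X}\le\|Z\|_{\mathcal X}$. Since
$\mathsf TV=z\cdot\nabla_a(F\eta)-\eta\cdot\partial W$, the frequency
restriction gives the bound for $\mathsf T$.
\end{proof}

\subsection{The nonlinear equation}

\begin{proposition}\label{prop:exact}
There is a real solution $v$ of \eqref{eq:v}, with $v(0)=0$ and $\bd\cdot v=0$,
such that $v$, $\bd_iv$ and $\bd_i\bd_jv$ are bounded by one. The field
$u=\bar u+(W+v)^\natural$ is a smooth solution of the Navier--Stokes equations
on $[0,S]\times\T^3$.
\end{proposition}
\begin{proof}
The function $\Lambda^{1/2}(1+\rho|\zeta|)^3$ at $\zeta+\zeta'$ is at most $C$
times the sum of its values at $\zeta$ and $\zeta'$. Also
$\sum_{\Z^4}(1+\rho|\zeta|)^{-6}\lesssim1$. The inequalities of Young and
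Cauchy--Schwarz therefore give
\[
 \|\Lambda^{1/2}w(ff')\|\lesssim e^\Gamma
 \bigl(\|\Lambda^{1/2}wf\|\,\|wf'\|+\|wf\|\,\|\Lambda^{1/2}wf'\|\bigr).
\]
If $\bd\cdot v=0$, then $v\cdot\bd v'=\partial_j((F^{-1}v)_jv')$, where
$\partial_j$ is a component of $\partial$. Hence
\[
 \|v\cdot\bd v'\|_{\mathcal Y}
 \lesssim\lambda e^\Gamma\|v\|_{\mathcal X}\|v'\|_{\mathcal X}.
\]

Put $v=V+\mathsf TV$. By Lemmas~\ref{lem:oseen} and~\ref{lem:shift}, $v$ solves
\eqref{eq:v} if
\[
 V=-\mathcal R\bigl(r+W\cdot\bd V+(Z-Z^{\rm lo})\cdot\partial W+\mathcal EV
   +v\cdot\bd v\bigr).
\]
Consider the right side as a map on the real divergence-free fields in
$\mathcal X$. Its constant term is $\lesssim e^{-2n}$, by \eqref{eq:residual}.
Its linear part has norm $\lesssim A$, by \eqref{eq:high} and
Lemma~\ref{lem:shift}. Its quadratic part has norm
$\lesssim\lambda^3e^\Gamma$. The powers of $D$ in these bounds are at most
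$\lambda$. By \eqref{eq:n}, the map is therefore a contraction of the ball of
radius $e^{-3n/2}$.

Since $w\ge e^{-\Gamma}e^{\rho|\zeta|}$, the fixed point gives a field $v$ that
is analytic in $(a,s)$, uniformly in time. Its derivatives under $\bd$ through
order two are $\lesssim\lambda^3e^\Gamma e^{-3n/2}$, and so are at most one.
The field $u$ is absolutely continuous in time with values in every $C^m$, and
it solves the Navier--Stokes equations for almost every time. The projected
equation then shows that it is smooth in time as well.
\end{proof}

\section{The dissipation and the vanishing viscosity limit}\label{sec:limit}

\subsection{Estimates for the exact solution}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
Let $u$ be the solution of Proposition~\ref{prop:exact}. At time zero $Y$ is
the identity and $v=0$, so
\[
 u(0,x)-U(0,x)=\beta(0,x)+z(0,x,\kk\cdot x).
\]
By \eqref{eq:approx}, $|\beta|\lesssim A^2$ and $|z(0)|\lesssim e^{-L}$ on a
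strip of width $2\rho$. Cauchy's inequalities and $\lambda\le\nu^{-1}$ give
\eqref{eq:data}.

Next, $(\nabla u)\circ Y=M+\bd W+\bd v$ at $s=\kk\cdot a$. By
\eqref{eq:approx} and $\lambda A^2\ge1$,
\[
 \Bigl|(\nabla u)\circ Y-2\pi\lambda A\,g\cos(2\pi\kk\cdot a)\,
   F_0\mathbf y\otimes F_0^{-T}k\Bigr|\lesssim\lambda A^2,\qquad
 |\nabla^2u|\lesssim\lambda^2A .
\]
Decrease the number $\ell\gtrsim1$ of Lemma~\ref{lem:trans} so that
$\ell\le1/\mm$. For $S-\ell\le t\le S$ and $|a|\le\ell$, we then have
$g\ge e^{-\pi^2}$ and $|F_0\mathbf y\otimes F_0^{-T}k|\ge D^{-6}$. Since
$\lambda\ell\ge1$, the average of $|\cos(2\pi\kk\cdot a)|$ over this ball is at
least an absolute constant. The map $Y$ preserves volume, so
\begin{equation}\label{eq:L1}
 \int_0^S\|\nabla u\|_{L^1}\dd t\gtrsim\lambda A .
\end{equation}
By Cauchy--Schwarz and \eqref{eq:lambda},
$\nu\int_0^S\|\nabla u\|_{L^2}^2\dd t\gtrsim\nu\lambda^2A^2\ge A^3$. This
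gives the first bound of \eqref{eq:lower}.

For some coordinate vector $e_i$, \eqref{eq:L1} holds with $\partial_iu$ in
place of $\nabla u$. For $h=|h|e_i$, Taylor's formula gives
\[
 \|u(t,\cdot+h)-u(t,\cdot)\|_{L^1}
 \ge|h|\,\|\partial_iu\|_{L^1}-|h|^2\|\nabla^2u\|_\infty .
\]
Take $|h|=D^{-C}\lambda^{-1}$ with $C$ large. The time integral is then
$\gtrsim A$, and hence at least $A^2$. Finally, \eqref{eq:lambda} and
\eqref{eq:hyp} give $\nu^{1/2}\le|h|\le(\nu/A)^{1/2}\le\nu^{2/5}$.
\end{proof}

\subsection{Choosing the parent for each viscosity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $l=|\log\nu|$. Decreasing $\omega$ strengthens the conclusion, so we may
assume that $\omega(\nu)\le\log l$ for small $\nu$. Choose the function
$\mathcal B$ of Subsection~\ref{sec:quoted} so large that, for every $s$,
\begin{equation}\label{eq:B}
 l^{6/c_0}>\mathcal B(s)\quad\Longrightarrow\quad
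 \omega(\nu)\ge36\,\KK(s)^3/c_0 .
\end{equation}
This is possible because $\omega(\nu)\to\infty$. Fix a corresponding cascade,
with its datum $u_0$ and its time $T_*$.

For small $\nu$, let $j$ be the least index with $\lambda_{j-1}^{c_0/6}\ge l$.
Then $j\to\infty$ as $\nu\to0$. Let $U=\widetilde U_j$ be the amplifier of
Proposition~\ref{prop:amp}, and put $T_\nu=S$ and $A=D^{-\KK_j/4}$. Since
$t_j\le S\le\widetilde S_j$, we have $T_\nu\to T_*$. By the choice of $j$ and
\eqref{eq:schedule},
\[
 L\ge l^2,\qquad\mathcal B(q_j)\le\lambda_{j-2}<l^{6/c_0},\qquad
 D=\lambda_{j-2}^{6\KK_{j-1}\KK_j}\le l^{36\KK_j^2/c_0}.
\]
Thus \eqref{eq:B} gives
\begin{equation}\label{eq:A}
 A^4=D^{-\KK_j}\ge l^{-36\KK_j^3/c_0}\ge l^{-\omega(\nu)}.
\end{equation}

We check \eqref{eq:hyp} for small $\nu$. We have $A\le D^{-C_*}$ because
$\KK_j\to\infty$, and $\|R\|_\infty\le A^2$ by Proposition~\ref{prop:amp}. Also
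$e^{-L}\le e^{-l^2}\le\nu$, and $A^5\ge\exp(-2(\log l)^2)\ge\nu$. Let $u^\nu$ be
the solution given by Theorem~\ref{thm:wave}. Then \eqref{eq:lower} and
\eqref{eq:A} give \eqref{eq:main1} and \eqref{eq:main2}.

It remains to show that the data converge. Fix $m$. In \eqref{eq:data}, the
first term is $C_mD^{C_*(m+1)-\KK_j/2}$, which tends to zero. Since
$D\le\nu^{-1}$, the second is at most $C_m\exp((C_*(m+1)+m)l-l^2)$, which also
tends to zero. By (P2), $\|\widetilde U_j(0)-U_{j-1}(0)\|_{C^m}\le\lambda_j^{-1}$
once $q_j\ge m$. Finally, $U_{j-1}(0)\to u_0$ in $C^m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $\omega(\nu)=\log|\log\nu|$ for small $\nu$, and take $T>T_*$. By
weak--strong uniqueness~\cite{Serrin}, every Leray--Hopf solution agrees with
the smooth solution on $[0,T_\nu]$. The first limit follows from
\eqref{eq:main1}. For the second we may assume $\alpha<1$. By \eqref{eq:main2},
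the norm is at least a constant times
$\nu^{-2\alpha/5}|\log\nu|^{-\omega(\nu)}$, which tends to infinity.
\end{proof}

\appendix
\section{Exponential weights}\label{app:weights}

Call a function $w$ on $\Z^4$ \emph{admissible} if it is bounded below by a
positive constant and
\[
 |\log w(\zeta)-\log w(\zeta')|\le6\rho|\zeta-\zeta'|.
\]
Put $[f]=\sum_\zeta|\widehat f(\zeta)|e^{6\rho|\zeta|}$. This is an algebra
norm, and Young's inequality gives
\begin{equation}\label{eq:mult}
 \|w(fe)\|\le[f]\,\|we\|,\qquad
 \|w(fe)-f\,we\|\le\sum_\zeta|\widehat f(\zeta)|\bigl(e^{6\rho|\zeta|}-1\bigr)\|we\|.
\end{equation}
If $f$ is holomorphic and bounded by $B$ on $|\Imm(a,s)|<\rho$, then
$|\widehat f(\zeta)|\le Be^{-2\pi\rho|\zeta|}$, so $[f]\le C\rho^{-4}B$.

Let $\mathcal G$ be the closure in $L^2(\T^4)$ of the fields $\partial q$. It
consists of the fields $e$ for which $\widehat e(\zeta)$ is a multiple of
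$\zeta_a+\zeta_s\kk$, so it is invariant under bounded scalar Fourier
multipliers. The vector $\zeta_a+\zeta_s\kk$ lies in $\Z^3$. Hence a smooth
element of $\mathcal G$ equals $\partial q$ for a smooth $q$. At each time, let
$\QQ$ be the orthogonal projection onto $F^{-T}\mathcal G$, which is the
closure of the gradients $\bd q$.

It is essential that the exponent in the next lemma does not depend on $\rho$.
This allows us to choose $n$ after $\Gamma$ in \eqref{eq:par}.

\begin{lemma}\label{lem:weights}
There is an absolute $C_4$ with the following property. Suppose that $\rho$,
$[F^{\pm1}-F_0^{\pm1}]$ and $[F_t-\partial_tF_0]$ are at most $D^{-C_4}$. Then,
for every admissible $w$,
\[
 \Ree(wGe,we)\ge\tfrac12D^{-2}\|we\|^2,\qquad
 \|w\QQ f\|\le D^{C_4}\|wf\|,\qquad
 \|w(\Id-2\QQ)Mf\|\le\tfrac12D^{C_4}\|wf\|.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:analytic}, the coefficients of the parent are holomorphic on
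a strip of width $D^{-C_1}$. For $\rho\le D^{-C_1}/2$ it follows that
\[
 [F_0^{\pm1}]+[\partial_tF_0]\le D^C,\qquad
 \sum_\zeta|\widehat G_0(\zeta)|\bigl(e^{6\rho|\zeta|}-1\bigr)\le\rho D^C,
\]
where $C$ depends on neither $\rho$ nor $C_4$. Consequently
$[F^{\pm1}]+[M]\le D^C$ and $[G-G_0]\le D^{C-C_4}$, with the same convention.
Since $G_0\ge D^{-2}\Id$, \eqref{eq:mult} gives the first inequality when $C_4$
is large.

Write $\QQ f=F^{-T}e$ with $e\in\mathcal G$. Then $(Ge,e')=(F^{-1}f,e')$ for
all $e'\in\mathcal G$. If $w$ is bounded, take $e'=w^2e$ to obtain
$\|we\|\le2D^2\|wF^{-1}f\|$. In general apply this to the admissible weights
$\min(w,i)$ and let $i\to\infty$. Thus $\|w\QQ f\|\le D^C\|wf\|$, again with
$C$ independent of $C_4$. Enlarging $C_4$ gives the last two inequalities.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alinhac} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989).
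\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{AM} D. G. Andrews and M. E. McIntyre, \emph{An exact theory of nonlinear waves on a Lagrangian-mean flow}, J. Fluid Mech. 89 (1978).
\bibitem{Brenier} Y. Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. 2 (1989).
\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis and M. Sorella, \emph{Onsager critical solutions of the forced Navier--Stokes equations}, Commun. Pure Appl. Anal. 23 (2024).
\bibitem{BDL} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. 400 (2023); arXiv:2207.06301.
\bibitem{CG} G.-Q. Chen and J. Glimm, \emph{Kolmogorov's theory of turbulence and inviscid limit of the Navier--Stokes equations in $\R^3$}, Comm. Math. Phys. 310 (2012).
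\bibitem{CP} A. Cheskidov and Q. Peng, \emph{Anomalous dissipation at Onsager-critical regularity}, arXiv:2512.24568.
\bibitem{Cheverry} C. Cheverry, \emph{Cascade of phases in turbulent flows}, Bull. Soc. Math. France 134 (2006).
\bibitem{CV} P. Constantin and V. Vicol, \emph{Remarks on high Reynolds numbers hydrodynamics and the inviscid limit}, J. Nonlinear Sci. 28 (2018).
\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.
\bibitem{CC} A. D. D. Craik and W. O. Criminale, \emph{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London A 406 (1986).
\bibitem{Drivas} T. D. Drivas, \emph{Mathematical theorems on turbulence}, arXiv:2601.09619.
\bibitem{DE} T. D. Drivas and G. L. Eyink, \emph{An Onsager singularity theorem for Leray solutions of incompressible Navier--Stokes}, Nonlinearity 32 (2019); arXiv:1710.05205.
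\bibitem{DN} T. D. Drivas and H. Q. Nguyen, \emph{Remarks on the emergence of weak Euler solutions in the vanishing viscosity limit}, J. Nonlinear Sci. 29 (2019).
\bibitem{FT} C. Foias and R. Temam, \emph{Gevrey class regularity for the solutions of the Navier--Stokes equations}, J. Funct. Anal. 87 (1989).
\bibitem{IDES} K. P. Iyer, T. D. Drivas, G. L. Eyink and K. R. Sreenivasan, \emph{Whither the zeroth law of turbulence?}, preprint (2025).
\bibitem{JY1} I.-J. Jeong and T. Yoneda, \emph{Vortex stretching and enhanced dissipation for the incompressible 3D Navier--Stokes equations}, Math. Ann. 380 (2021); arXiv:2001.02333.
\bibitem{JY2} I.-J. Jeong and T. Yoneda, \emph{Quasi-streamwise vortices and enhanced dissipation for the incompressible 3D Navier--Stokes equations}, arXiv:2012.14621.
\bibitem{Kato} T. Kato, \emph{Nonstationary flows of viscous and ideal fluids in $\R^3$}, J. Funct. Anal. 9 (1972).
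\bibitem{K41} A. N. Kolmogorov, \emph{The local structure of turbulence in incompressible viscous fluid for very large Reynolds numbers}, Dokl. Akad. Nauk SSSR 30 (1941).
\bibitem{Li} C. Li, \emph{An annular spiral construction for anomalous dissipation in the forced Navier--Stokes equations}, arXiv:2611.29458.
\bibitem{Masmoudi} N. Masmoudi, \emph{Remarks about the inviscid limit of the Navier--Stokes system}, Comm. Math. Phys. 270 (2007).
\bibitem{Neishtadt} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).
\bibitem{OpenAI} OpenAI, preprint on finite-time blowup for the unforced Euler equations (2026).
\bibitem{Serrin} J. Serrin, \emph{The initial value problem for the Navier--Stokes equations}, in Nonlinear Problems, Univ. of Wisconsin Press (1963).
\bibitem{Zheng} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.
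\end{thebibliography}
\end{document}
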